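\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb,enumitem}
\setlist{nolistsep}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bQ}{\mathbf Q}\newcommand{\bZ}{\mathbf Z}\newcommand{\bF}{\mathbf F}
\newcommand{\bA}{\mathbf A}\newcommand{\bP}{\mathbf P}\newcommand{\bR}{\mathbf R}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}\newcommand{\ft}{\mathfrak t}\newcommand{\fP}{\mathfrak P}
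\newcommand{\rhobar}{\overline\rho}
\newcommand{\ps}[1]{[\![#1]\!]}

\title{Irreducibility in completed cohomology for~$\GL_n(\bQ_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge2$ and let $p>10n^3$ be a prime.
Consider the completed cohomology of a definite unitary group of rank~$n$ at minimal level, localized at a Galois representation which is tr\`es ramifi\'ee at a split place above~$p$.
We prove that the Hecke eigenspace of every automorphic form which is supercuspidal there, of large conductor congruent to~$1$ modulo~$n$, is an absolutely irreducible Banach representation of~$\GL_n(\bQ_p)$.
We also compute exactly the characteristic cycle of the mod~$p$ eigenspace.
\end{abstract}

\maketitle

\section{Introduction}

Let $F/\bQ_p$ be finite. The candidates for a $p$-adic Langlands correspondence for $\GL_n(F)$ are Hecke eigenspaces in completed cohomology, and one expects them to be irreducible when the local Galois representation is.
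This is known for $\GL_2(\bQ_p)$ by~\cite{Eme}.
For $\GL_2(F)$ with $F$ unramified, it is proved in~\cite{BHHMS2} when the residual representation is irreducible and generic, by showing that the mod~$p$ eigenspace is already irreducible.
We know of no such result for $n\ge3$.

Sorgdrager~\cite{Sor} bounded the GK-dimension of Banach representations of $\GL_2(F)$ by means of the Casimir operator.
Building on this and on work of Zhao~\cite{Zhao}, Dotto, Le, Le Hung and Morra~\cite{DLLM} proved that the mod~$p$ eigenspaces for $\GL_2(F)$ have finite length.
As they point out, this approach yields neither the characteristic cycle nor irreducibility, and the methods of~\cite{BHHMS,BHHMS2}, which do, have not been extended to~$\GL_n$.

We obtain both for $\GL_n(\bQ_p)$, for all~$n$ and for one family of residual representations.
We need the following notation:
\begin{enumerate}
\item $n\ge2$, $G:=\GL_n(\bQ_p)$, $K:=\GL_n(\bZ_p)$, $K_s:=1+p^sM_n(\bZ_p)$, and $\fP$ is the radical of the upper-triangular Iwahori order.
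\item $N:=n(n-1)/2$ and $N^+:=n(n+1)/2$.
\item $E/\bQ_p$ is finite, with integers~$\cO$, uniformizer~$\varpi$ and residue field~$\bF$. The cyclotomic character~$\varepsilon$ has Hodge--Tate weight~$-1$ and reduction~$\omega$.
\item For $\rhobar:G_{\bQ_p}\to\GL_n(\bF)$, $R$ is the universal lifting ring over $W(\bF)$. For $\lambda$ dominant, $R(\lambda)$ is its reduced $p$-torsion free crystalline quotient with weights $\lambda_i+n-i$, and $V_\lambda$ is the dual Weyl module over~$\cO$.
\end{enumerate}

\begin{defn}
We call $\rhobar$ \emph{tr\`es ramifi\'ee} if it is upper triangular with diagonal $1,\omega^{-1},\dots,\omega^{1-n}$, and each of its $n-1$ consecutive extension classes in $H^1(G_{\bQ_p},\omega)$ has nonzero cup product with the unramified line in $H^1(G_{\bQ_p},\bF)$.
(Twisting by a character would change nothing below.)
\end{defn}

\begin{defn}\label{def:patched}
A \emph{minimal patched module} for $\rhobar$ consists of a power series ring $(R_\infty,\fm)$ over $R\otimes_{W(\bF)}\cO$ and a nonzero finitely generated $R_\infty\ps K$-module $M_\infty$, with a compatible $R_\infty$-linear action of~$G$, such that:
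\begin{enumerate}
\item $M_\infty$ is projective as a compact $\cO\ps K$-module, and
\item for each~$\lambda$, the module $M_\infty(V_\lambda):=(V_\lambda\otimes M_\infty)_K$ is zero or maximal Cohen--Macaulay over $R_\infty\otimes_RR(\lambda)$, of generic rank at most one.
\end{enumerate}
\end{defn}

Put $\pi:=(M_\infty/\fm)^\vee$.
A \emph{point} is an $\cO$-algebra map $x:R_\infty\to\cO_{E'}$ with $E'/E$ finite. It defines $M_x:=M_\infty\otimes_x\cO_{E'}$ and the admissible unitary Banach representation $\Pi_x:=\Hom^{\mathrm{cts}}_{\cO_{E'}}(M_x,E')$.
We say that $x$ has \emph{type $d\ge1$} if, after enlarging~$E'$, $\Pi_x$ contains a nonzero finite-dimensional $K_1$-representation $\tau\otimes V$, where $V$ is algebraic and $1+p^d\fP$ acts on~$\tau$ by a character of
$(1+p^d\fP)/(1+p^d\fP^2)\cong\bF_p^n$ which is nontrivial on each of the $n$ root groups.

The graded ring of $\bF\ps{K_1}$ is the coordinate ring of the space of $n\times n$ matrices $\xi=(\xi_{ij})$.
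For a finitely generated $\bF\ps{K_1}$-module $M$ of dimension at most~$N$, let $\CC(M)$ be the $N$-dimensional cycle of $\gr M$, and $e(M)$ its degree. Write $\xi^{(p)}:=(\xi_{ij}^p)$ and
\[
\det(X+\xi+T\xi^{(p)})=\sum_{0\le j\le i\le n}H_{i,j}(\xi)X^{n-i}T^j.
\]
Then $H_{i,i}=H_{i,0}^p$. Let $Z_0$ be the scheme cut out by the $N^+$ polynomials $H_{i,j}$ with $j<i$.
Our main theorem is as follows.

\begin{thm}\label{thm:main}
Assume $p>10n^3$. Let $\rhobar$ be tr\`es ramifi\'ee, and let $M_\infty$ be a minimal patched module for~$\rhobar$.
\begin{enumerate}
\item $\pi$ has GK-dimension~$N$, and $\CC(\pi^\vee)=[Z_0]$.
\item Let $\fa\subset R_\infty$ be an ideal such that $M_\infty/\fa$ is finitely generated over $\cO\ps K$. There is an integer~$d_0$ such that $\Pi_x$ is absolutely topologically irreducible whenever $x$ is congruent modulo~$p$ to a point of $R_\infty/\fa$ of type $d\ge d_0$.
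\end{enumerate}
\end{thm}

To apply this, let $\widehat S$ be the localized completed cohomology of a definite unitary group at a split place~$v$ with completion~$\bQ_p$, under the Taylor--Wiles and minimal level hypotheses of~\cite[\S2]{CEGGPS}.
Assume that the residual representation at~$v$ is tr\`es ramifi\'ee, and that the local conditions at the other places above~$p$ are formally smooth.
Up to the usual duality conventions, \cite[\S\S2, 4]{CEGGPS} then provides a minimal patched module and an ideal~$\fa$ such that $M_\infty/\fa$ is dual to the unit ball of~$\widehat S$. The Hecke eigenspaces of $\widehat S$ are the~$\Pi_x$ with $x(\fa)=0$.
Every tr\`es ramifi\'ee $\rhobar$ occurs: in the globalization of \emph{loc.\ cit.}, impose at the other places the smooth ordinary condition $R(\lambda_0)$ of Lem.\ \ref{lem:coords}.

\begin{cor}\label{cor:global}
Assume $p>10n^3$. There is an integer~$d_0$ with the following property.
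If an automorphic representation of any weight contributes to~$\widehat S$, and its component at~$v$ is supercuspidal of depth $d+\frac1n$ with $d\in\bZ_{\ge d_0}$, then its Hecke eigenspace in~$\widehat S$ is absolutely topologically irreducible.
In particular, the locally algebraic vectors are dense in this eigenspace.
\end{cor}

Indeed, the minimal $K$-types~\cite{MP} of depth $d+\frac1n$, which corresponds to conductor exponent $n(d+1)+1$, are the characters in the definition of type~$d$.
Since $\widehat S$ is injective as a representation of~$K$, such automorphic representations exist for every~$d\ge1$ and every weight.
Combining Thm.\ \ref{thm:main}(1) with Lem.\ \ref{lem:hitchin}, we also get:

\begin{cor}
In the setting of Thm.\ \ref{thm:main},
\[
e(\pi^\vee)=e_0:=\prod_{0\le j<i\le n}\bigl(i+(p-1)j\bigr),
\]
and the nilradical of each $\bF_p$-rational Borel subalgebra has multiplicity $\prod_{i=1}^{n-1}\binom ni$ in $\CC(\pi^\vee)$.
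\end{cor}

The last number is the dimension of the representation $\bigotimes_{i}\wedge^i\rhobar$ that appears in the conjectures of~\cite{BHHMS2}.

\begin{rmk}
Here $\pi$ is reducible: it strictly contains a Steinberg representation (Lem.\ \ref{lem:structure}). So irreducibility cannot be read off modulo~$\varpi$.
Our result falls short of the general expectation: it treats one family of $\rhobar$ and a restricted set of points, and $d_0$ is not effective.
\end{rmk}

\begin{rmk}
We owe to~\cite{Sor} the idea of expanding the symbol of a Casimir operator at large radius in powers of the symbol of~$p$, and also Lem.\ \ref{lem:groebner}(2) for the parameter~$\varpi$, which goes back to~\cite{ST}.
Lem.\ \ref{lem:casimir} is a form of a theorem of~\cite{DPS}, and Lem.\ \ref{lem:regular} is a form of the miracle flatness of~\cite{GN}.
Supercuspidal types of growing depth were used to probe completed cohomology in~\cite{EP}.
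In Lem.\ \ref{lem:hitchin}, part~(1) adapts an argument of Ginzburg~\cite{Gin} (compare~\cite{CM}), and part~(3) is an analogue of a formula of~\cite{HH}.
\end{rmk}

\section{Proof of Thm.\ \ref{thm:main}}

The proof plays two estimates against each other.
A nearly optimal bound for Sen weights gives $e(\pi^\vee)<2e_0$ (Prop.\ \ref{prop:upper}).
On the other hand, if $x$ has large type, then at a suitable radius $M_x$ is supported on a smooth deformation of~$Z_0$ whose components are permuted transitively by~$K$ (Prop.\ \ref{prop:good}).
This forces every subrepresentation of $\Pi_x$ to have multiplicity divisible by~$e_0$.
We keep the hypotheses of Thm.\ \ref{thm:main}, and put $\eta:=1/(p-1)$.

\subsection{The Hitchin map}
For $c\in\overline\bF_p$, let $Z_c$ be the scheme defined by $H_{n,1}=c$ and the vanishing of the other $H_{i,j}$ with $j<i$.

\begin{lemma}\label{lem:hitchin}
\begin{enumerate}
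\item $Z_0$ is a complete intersection of dimension~$N$ and degree~$e_0$.
\item If $c\ne0$, then $Z_c$ is smooth and $\GL_n(\bF_p)$ permutes its components transitively.
\item The space $\fn$ of strictly upper triangular matrices has multiplicity $\prod_i\binom ni$ in~$Z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be a nilpotent orbit and $\nu\in O(\bF_p)$. Let $P_{O,c}\subset O\times O$ be the scheme of pairs with $\det(X+\xi+T\xi')=X^n+cT$.
The pullback of $Z_c\cap O$ along the smooth surjection $g\mapsto g\nu g^{-1}$ is the preimage of
$U:=\{u\in\GL_n:(\nu,u\nu u^{-1})\in P_{O,c}\}$
under the Lang map $g\mapsto g^{-1}g^{(p)}$, which is a $\GL_n(\bF_p)$-torsor.
In particular $\dim(Z_c\cap O)=\dim P_{O,c}-\dim O$.

(1) Let $Y\subset P_{O,0}$ be a smooth irreducible locally closed subset on which $\xi+\xi'$ stays in one orbit~$O'$. It suffices to prove $\dim Y\le\dim O+N$.
Triangularize the nilpotent pencil $a\xi+a'\xi'$ at the generic point of $Y\times\bP^1$. After shrinking~$Y$, this gives a map $\phi$ from $Y\times\bP^1$ to the flag variety such that $a\xi+a'\xi'$ is a cotangent vector at~$\phi$.
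Its pairing with the derivative of $\phi$ along~$Y$ is a section of $\Omega^1_Y\boxtimes\cO_{\bP^1}(1)$, so its values satisfy $\alpha_{1,0}+\alpha_{0,1}=\alpha_{1,1}$.

For fixed $(a,a')$, write generically on~$Y$ the matrix as $g\nu'g^{-1}$ with $\nu'\in\fn$ constant, and the flag as $gh\dot wB$ with $h$ in the upper triangular Borel subgroup~$B$. Then
$\alpha_{a,a'}=\tr(\nu'g^{-1}dg)+\tr(\nu'\,dh\,h^{-1})=\tr(\nu'g^{-1}dg)$,
whose differential is the pullback of the Kirillov--Kostant form.
Hence $Y$ is isotropic in $O\times O\times O'$, with the form on $O'$ negated, and $\dim Y\le\dim O+\frac12\dim O'\le\dim O+N$.

(2) If $\xi$ has corank at least two, then $T^2$ divides $\det(\xi+T\xi')$. So $Z_c$ is a subscheme of the regular orbit~$O$, along which the $H_{i,0}$ have independent differentials.
The plane curve $X^n+cTS^{n-1}=0$ is integral. For $(\xi,\xi')\in P_{O,c}$ all nonzero members of the pencil are regular, so the cokernel of $X+S\xi+T\xi'$ is a line bundle on this curve.
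This makes $P_{O,c}$ a $\mathrm{PGL}_n$-torsor over an open subset of one component of the Picard scheme~\cite[\S1]{Bea}. So $P_{O,c}$ is smooth and irreducible.
Since centralizers are smooth and connected, the same holds for~$U$, and (2) follows.

(3) Write $\xi=\nu+\beta$, where $\nu$ is now the generic point of~$\fn$ and $\beta$ is lower triangular. Give $\beta_{ij}$ weight $i-j+1$.
Then $H_{i,j}$ has weight at least~$i$. Its part of weight~$i$ is the corresponding coefficient of $\det(X+B(T))$, where $B(T)$ is $\beta$ with the entries $\nu_{l,l+1}+T\nu_{l,l+1}^p$ added on the superdiagonal.
These entries vanish at distinct values $T_1,\dots,T_{n-1}$; let $T_n$ be any other value.
If all $B(T)$ are nilpotent, so is the upper left $l\times l$ block of $B(T_l)$. If the first $l-1$ rows of $\beta$ vanish, this block is a rescaled companion matrix, so row~$l$ vanishes too. Thus $\beta=0$.
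So these initial forms are a regular sequence, and the multiplicity is $\prod_ii^i/\prod_kk^{n+1-k}=\prod_i\binom ni$.
\end{proof}

\subsection{The patched module}
Put $\lambda_0:=(p-1)(n-1,\dots,1,0)$. The reduction of $V_{\lambda_0}$ is the Steinberg representation $\St$ of $\GL_n(\bF_p)$, which is projective and self-dual of dimension~$p^N$.

\begin{lemma}\label{lem:wach}
Assume $0\le\lambda_i-\lambda_{i+1}\le p-1$ and $0\le\lambda_n<p-1$. If $\rho$ is a point of $R(\lambda)$, then $\lambda=\lambda_0$, and $\rho$ is conjugate to an upper triangular representation whose diagonal is $(\varepsilon^{(1-i)p})_i$ on inertia.
\end{lemma}

\begin{proof}
Let $\mathbf N$ be the Wach module of~$\rho$ \cite{Ber}. It is a lattice over $\cO_{E'}\ps u$ in the $(\varphi,\Gamma)$-module, a generator $\gamma$ of~$\Gamma$ acts trivially on $\mathbf N/u$, and $(\mathbf N/u)[1/p]=D_{\mathrm{cris}}(\rho)$. With $q=\varphi(u)/u$, the matrix $\Phi$ of $\varphi$ is such that $q^{-\lambda_n}\Phi$ and $q^{\lambda_1+n-1}\Phi^{-1}$ are integral.

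The reduction of $\mathbf N$ has a basis $u^{k_i}e_i$ adapted to the filtration of~$\rhobar$, where $e_i$ lifts the standard basis for~$\omega^{1-i}$. We get $k_i\equiv i-1\pmod{p-1}$ and $\lambda_n\le k_i\le\lambda_1+n-1$.
The coefficient $g$ of $e_i$ in $\gamma e_{i+1}$ is divisible by $u^{k_i-k_{i+1}+1}$.
In the Herr complex~\cite{Her}, the cup product of the $i$th extension class with the unramified class is, up to a scalar, the image of~$g$ in $D(\omega)/(\varphi-1,\gamma-1)$.
A series without pole has image zero: constants lie in the image of $\gamma-1$, and multiples of~$u$ in that of $\varphi-1$.
Hence $k_{i+1}-k_i>1$, and so $k_{i+1}-k_i\ge p$.
Since $\lambda_1+n-1-\lambda_n\le(n-1)p$, this forces $\lambda=\lambda_0$ and $k_i=(i-1)p$.

Now $q^{-(k_1+\dots+k_i)}\varphi$ preserves $\wedge^i\mathbf N$, the Wach module of $\wedge^i\rho$, and has a nonzero eigenvalue modulo the maximal ideal. So the Newton and Hodge polygons of $D_{\mathrm{cris}}(\rho)$ agree, and $\rho$ is ordinary.
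\end{proof}

Choose $g_0\in G_{\bQ_p}$ with $\omega(g_0)$ of order $p-1$. Conjugate the universal lift $\rho=(\rho_{ij})$ so that $\rho(g_0)$ is diagonal and $\rho$ is still residually upper triangular.

\begin{lemma}\label{lem:coords}
$R$ is a power series ring over $W(\bF)$. One can choose $N^+$ of the variables, say $f_1,\dots,f_{N^+}$, and give them weights $m_1,\dots,m_{N^+}\ge1$ with $\prod_lm_l=\prod_{i=1}^ni!$, so that $R/(f)=R(\lambda_0)$ and the following holds. Let $\mathrm{Fil}^k$ be the ideal generated by the monomials in~$f$ of weight at least~$k$. Then $\rho_{ij}(g)\in\mathrm{Fil}^{i-j+1}$ for $i>j$ and all~$g$, and $\rho_{ii}(g)-\varepsilon(g)^{(1-i)p}\in\mathrm{Fil}^1$ for $g$ in inertia.
\end{lemma}

\begin{proof}
For $k\ge1$ let $J_k$ be generated by the $\rho_{ij}(g)$ with $i-j\ge k$. Let $J_0$ be generated by $J_1$ and the $\rho_{ii}(g)-\varepsilon(g)^{(1-i)p}$ for $g$ in inertia.
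Put $J_k':=J_{k+1}+\sum_{0<a<k}J_aJ_{k-a}$.
If $i-j=k\ge1$, then $\rho_{ij}$ defines modulo $J_k'+\fm_RJ_k$ a cocycle for $\omega^{-k}$ vanishing at~$g_0$. Since $\dim H^1(\omega^{-k})=1$, its values span at most a line.
Modulo $J_1$ each $\rho_{ii}$ is a character, and $\bZ_p^\times$ is procyclic.
So for all $k\ge0$, $J_k$ is generated by $J'_k$ and $n-k$ elements, to which we give weight $k+1$. These are the~$f_l$.
Substituting these relations into one another, and using $J_n=0$ and Krull's theorem, gives $J_k\subset\mathrm{Fil}^{k+1}$. In particular $J_0=(f)$.

Let $\fn\subset\fb\subset\operatorname{ad}\rhobar$ be the upper triangular subrepresentations, and $\ft=\fb/\fn$.
Then $H^2(\fn)=H^2(\omega)^{n-1}$, and by hypothesis the unramified classes in $H^1(\ft)$ surject onto it.
So $H^2(\fb)=H^2(\operatorname{ad}\rhobar)=0$, and $H^1(\fb)$ surjects onto $H^1(\ft)/H^1_{\mathrm{unr}}(\ft)$.
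Hence $R$ is formally smooth of relative dimension $2n^2$. The tangent space of $R/(p,J_0)$ has dimension $N+\dim Z^1(\fb)-n=2n^2-N^+$, where $N$ accounts for the choice of flag.
So the $f_l$ are part of a system of variables.
Ordinary representations with weights $0,p,\dots,(n-1)p$ are crystalline, so $R/J_0$ and $R(\lambda_0)$ have the same points by Lem.\ \ref{lem:wach}. Being reduced and $p$-torsion free, they are equal.
\end{proof}

Write $R_\infty=\cO\ps{f,y}$, where $y$ consists of the remaining variables of~$R$ and the patching variables.

\begin{lemma}\label{lem:structure}
$M_\infty$ is projective over $\cO\ps y\ps K$, and free of rank $p^N$ over $\cO\ps y\ps{K_1}$.
Every nonzero $G$-subrepresentation of $\pi\otimes\overline\bF_p$ contains a twist of the Steinberg representation of~$G$, and so has GK-dimension at least~$N$.
\end{lemma}

\begin{proof}
By Def.\ \ref{def:patched} and Lems.\ \ref{lem:wach} and \ref{lem:coords}, $\St$ is the only Serre weight in the $K$-cosocle of~$M_\infty$, and $M_\infty(V_{\lambda_0})$ is free of rank one over $\cO\ps y$.
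If $P$ is the projective cover of~$\St$, there is therefore a map $\cO\ps y\widehat\otimes P\to M_\infty$ which is an isomorphism on cosocles. It is an isomorphism because both sides are projective. This gives the first claim, and also $\pi^{K_1}=\St$.

So the pro-$p$ Iwahori invariants of~$\pi$ form a line, which lies in every nonzero subrepresentation. The Iwahori subgroup~$I$ fixes it, and $\sum_{g\in Q/I}g$ kills it for each minimal parahoric $I\subsetneq Q\subset K$.
The normalizer of~$I$ preserves the line, so the same holds for the remaining minimal parahoric.
These relations present the top compactly supported cohomology of the building. This is the Steinberg representation~\cite{BS}, which is irreducible in characteristic~$p$~\cite{GK}.
\end{proof}

Let $E_{ij}$ be the standard basis of $\mathfrak{gl}_n$. Given $s\ge1$, put $b_{ij}:=\exp(p^sE_{ij})-1\in\bZ_p\ps{K_s}$, so that $E_{ij}=p^{-s}\log(1+b_{ij})$.
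Distributions on $K_s$ are the series in ordered monomials $b^\alpha$ which converge on the open unit polydisc~\cite[\S4]{ST}.
Fix a basis $e_1,\dots,e_h$ of $M_\infty$ over $\cO\ps y\ps{K_s}$. The $f_l$ act by commuting matrices~$F_l$, and $M_\infty$ is the quotient of $R_\infty\ps{K_s}^h$ by the images of the $\phi_l:=F_l-f_l$.
All our modules will be presented in this way.

Define the Capelli elements $C_i\in Z(\mathfrak{gl}_n)$ and the rigid analytic functions $S_i$ on the generic fibre of~$R$ by
\[
\sum_iC_iX^{n-i}=\operatorname{cdet}\bigl((X+1-j)\delta_{ij}+E_{ij}\bigr),\qquad
\sum_iS_iX^{n-i}=\det(X+\Theta).
\]
Here $\operatorname{cdet}$ is the column determinant and $\Theta$ is the Sen operator of~$\rho$, normalized to be~$1$ for~$\varepsilon$.

\begin{lemma}\label{lem:casimir}
Each $(C_i-S_i)e_j$ lies in the sum of the images of the~$\phi_l$, over the ring of series in $f,y,b$ converging on the open unit polydisc.
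\end{lemma}

\begin{proof}
The $F_l$ are topologically nilpotent. By taking divided differences, it suffices to show $C_ie_j=S_i(F,y)e_j$, and for this we may specialize~$y$.
Then $C_i-S_i(F,y)$ is an endomorphism of a finite projective module over the distribution algebra of~$K$.
It vanishes on $(V_\lambda\otimes-)_K$ for all~$\lambda$, because both terms act by the $i$th elementary symmetric function of the $-(\lambda_j+n-j)$.
Since algebraic functions are dense in the locally analytic functions on~$K$, it is zero.
\end{proof}

\subsection{Filtrations}
Given coefficients with a valuation~$v$, and weights $w_{ij}>0$, put $v(\sum a_\alpha b^\alpha):=\min(v(a_\alpha)+w\cdot\alpha)$. We use two kinds of weights:
\begin{enumerate}
\item $s=1$, and all $w_{ij}$ equal one number, denoted~$w$;
\item $s=2p^2+1$ and $w^\sharp_{ij}:=p^{s-1-\epsilon_{ij}}$, where $\epsilon_{ij}:=\lfloor(i-j+1)/n\rfloor\in\{-1,0,1\}$.
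\end{enumerate}
In both cases $w_{ij}/\min w_{ij}$ defines a $p$-valuation on~$K_s$. Assume $v(p)>\min w_{ij}$, allowing $v(p)=\infty$.
By~\cite[\S4]{ST} and $[K_s,K_s]\subset K_s^{p^s}$, the product of two series $a,a'$ then differs from their commutative product by a term of valuation at least $v(a)+v(a')+\gamma$, for a constant $\gamma>0$.
We write $\sigma$ for principal symbols, so the graded ring is polynomial in the $\xi_{ij}=\sigma(b_{ij})$. Modules carry the quotient filtration.

In case~(1), with $t=v(p)$, we have
\[
v(E_{ij})=\mu(w,t):=\min_{l\ge0}\bigl(wp^l-(l+1)t\bigr).
\]
If $t=wp^{k-1}(p-1)$ with $k\ge1$, the minimum is negative and is attained exactly at $l=k-1$ and $l=k$. Therefore
\begin{equation}\label{eq:symbol}
v(C_i)=i\mu(w,t)=it(\eta-k),\qquad
\sigma(C_i)=\sum_{j=0}^i\sigma(p)^{-ik-j}H_{i,j}^{p^{k-1}}.
\end{equation}

In the next two lemmas, $S$ is one of $\cO\ps f$, $\bF\ps f$, $\cO_{E'}$, with its standard parameters $z_1,\dots,z_r$, and $M=S\ps{K_1}^h/I$.
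We give the $b_{ij}$ weight~$1$ and the $z_l$ weights $u=(u_l)$, with $v(p)>1$, and write $\gr_u$ for the associated graded.

\begin{lemma}\label{lem:groebner}
\begin{enumerate}
\item If $u'$ is close enough to~$u$, then $\gr_{u'}M=\gr_{u'}\gr_uM$.
\item Suppose $z_1,\dots,z_a$ is $M$-regular, with quotient~$\overline M$. If $u_1,\dots,u_a$ are large, the other weights being fixed, then $\gr_uM=(\gr_u\overline M)[z_1,\dots,z_a]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case the right side surjects onto the left. For (1), lift a universal Gr\"obner basis of $\gr_uI$ to~$I$. For (2), lift elements whose symbols generate the relations of $\gr_u\overline M$. These finitely many lifts have the expected symbols.

Choose a basis $\mathcal B$ of the right side consisting of monomials $z^\beta b^\alpha e_j$.
Every element of~$M$ is uniquely a series in~$\mathcal B$ with Teichm\"uller coefficients: in (1) because $\mathcal B$ is a basis of $\gr_uM$, and in (2) by regularity.
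If a proper subset of $\mathcal B$ spanned the left side, every element would have an expansion in that subset, contradicting uniqueness.
\end{proof}

\begin{lemma}\label{lem:cycle}
Suppose $z_1,\dots,z_r$ is $M$-regular and $\overline M=M/(z)$ has dimension at most~$N$.
Suppose that for all $\kappa>1$, each component of the support of $\gr_{\kappa u}M$ which dominates $\bA^r$ lies in $\bA^r\times Z_0$.
Let $Y_\kappa$ be the $(N+r)$-dimensional cycle of $\gr_{\kappa u}M$.
Then $Y_\kappa=\bA^r\times\CC(\overline M)$ for $\kappa>1$. Moreover, the components of $Y_1$ dominate~$\bA^r$, and $Y_1$ degenerates to $\bA^r\times\CC(\overline M)$ when the weights of the $z_l$ are increased.
\end{lemma}

\begin{proof}
The filtrations are linearly equivalent, so the dimension does not depend on~$\kappa$.
By Lem.\ \ref{lem:groebner}, the formula holds for large~$\kappa$, and for $\kappa'$ near $\kappa$ the cycle $Y_{\kappa'}$ is a limit of $Y_\kappa$ under rescaling of~$z$.
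So the set of $\kappa$ where the formula holds is open.
Let $\kappa\ge1$ be a limit of larger elements of this set. A component of $Y_\kappa$ lying over a hypersurface of $\bA^r$ would have a limit with the same property, so all components dominate~$\bA^r$.
If $\kappa>1$, they are products of $\bA^r$ with components of~$Z_0$, by Lem.\ \ref{lem:hitchin}(1). So $Y_\kappa$ equals its limit.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $\phi_1,\dots,\phi_r$ be commuting endomorphisms of a finite free module~$P$ over a Noetherian ring~$A$, and put $P_i:=P/(\phi_1,\dots,\phi_i)P$.
Suppose that for each~$i$, every subquotient $Q$ of $P_i$ has $\Ext^j_A(Q,A)=0$ for $j<i$.
Then the $\phi_l$ form a regular sequence, and $P_i$ has no nonzero submodule $Q$ with $\Ext_A^j(Q,A)=0$ for all $j\le i$.
\end{lemma}

\begin{proof}
If $\phi_1,\dots,\phi_i$ is regular, then $P_i$ has a free resolution of length~$i$, and the last claim for~$i$ follows by dimension shifting.
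As $P_i$ is Noetherian, the kernel of $\phi_{i+1}$ on $P_i$ embeds in $P_i/\phi_{i+1}^k$ for large~$k$. So it is an iterated extension of subquotients of $P_{i+1}$, hence zero.
\end{proof}

Over an Iwasawa algebra of~$K_1$, the hypothesis holds if $\gr P_i$ has codimension at least~$i$.

\subsection{The upper bound}

\begin{lemma}\label{lem:sen}
Let $k\ge1$, and let $\rho':G_{\bQ_p}\to\GL_n(\cO_{E'})$ satisfy $v_p(\rho'(g)-1)\ge p^{-k}$ on the inertia group of $\bQ_p(\mu_p)$.
Then its Sen weights have valuation at least $-k-4\eta$.
\end{lemma}

\begin{proof}
We run the Tate--Sen method with explicit constants.
Choose a finite unramified $L/\bQ_p$ such that the congruence holds on $G_{L_1}$, where $L_l:=L(\zeta_{p^l})$.
Let $\gamma\in\mathrm{Gal}(L_\infty/L_1)$ have $\varepsilon(\gamma)=1+p$. Put $a_l:=v_p(\zeta_{p^l}-1)$ and $a:=a_{k+1}=\eta p^{-k}$.

On $L_l$, the operator $\gamma-1$ raises valuations by at least $(p-1)a_l$.
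For $0<j<p$, it acts on $L_l\zeta_{p^{l+1}}^j$ as $(\zeta_{p^l}^j-1)\gamma+(\gamma-1)$ acts on~$L_l$, so it raises valuations by exactly~$a_l$.
The ring $\cO_{L_\infty}$ is the direct sum of $\cO_{L_{k+1}}$ and the $\cO_{L_l}\zeta_{p^{l+1}}^j$ with $l\ge k+1$, as an $\cO_{L_{k+1}}$-module.
Hence the projection $\widehat L_\infty\to L_{k+1}$ lowers valuations by at most $c_2:=a$. On its kernel, $(\gamma-1)^{-1}$ lowers them by at most $c_3:=2a$.

By \cite[Cor.\ 3.2.2]{BC}, where $c_1$ may be taken arbitrarily small, $\mathbf C_p\otimes_{\bQ_p}\rho'$ has a $G_{L_\infty}$-invariant basis in which the matrix $U$ of $\gamma$ satisfies $v_p(U-1)\ge p^{-k}-a>2c_2+2c_3$.
By \cite[Lem.\ 3.2.3, Cor.\ 3.2.4]{BC}, a further change of basis by a matrix $B$ with $v_p(B-1)\ge p^{-k}-a-c_2-c_3$ puts the entries of $U$ in $L_{k+1}\otimes E'$.
On the resulting $L_{k+1}\otimes E'$-module, $\gamma-1$ raises valuations by at least $p^{-k}-4a=(1-4\eta)p^{-k}$.
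So $\log\gamma$ has valuation at least $\min_l((1-4\eta)p^{l-k}-l)=1-4\eta-k$. The Sen operator is $\log\gamma/\log(1+p)$.
\end{proof}

\begin{prop}\label{prop:upper}
The module $\gr\pi^\vee$ is supported on~$Z_0$, and $e(\pi^\vee)<2e_0$.
Moreover $\dim M_\infty/(\varpi,y,f_1,\dots,f_i)\le n^2-i$ for all~$i$. For every point~$x$, the $\cO_{E'}\ps{K_1}$-module $M_x$ is $p$-torsion free and has no nonzero submodule of dimension at most~$N$.
\end{prop}

\begin{proof}
Put $\cM:=M_\infty/(y)$ and $\overline\cM:=\cM/\varpi$. At $y=0$ write $S_i=\sum c_\beta f^\beta$, with $c_\beta\in W(\bF)[1/p]$.
Consider a point with $v_p(f_l)\ge m_lp^{-k}$ for all~$l$, and conjugate $\rho$ so as to multiply $\rho_{ij}$ by $z^{j-i}$, where $v_p(z)=p^{-k}$.
By Lem.\ \ref{lem:coords}, the result satisfies the hypothesis of Lem.\ \ref{lem:sen}. The maximum principle gives
\begin{equation}\label{eq:growth}
v_p(c_\beta)+p^{-k}\,m\cdot\beta\ge-i(k+4\eta)\qquad(k\ge1).
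\end{equation}

Let $\kappa\ge\kappa_0:=(1+n\eta)/(1-4n\eta)$ and $k\ge2$. Give $b_{ij}$ weight~$1$, $f_l$ weight $\kappa m_l$, and $p$ weight $t=p^{k-1}(p-1)$. We claim that $v(S_i)>v(C_i)$.
For $c_\beta\neq0$, write $v_p(c_\beta)=-ik-j$ and $A=p^{-k}m\cdot\beta$. Note that $j$ is an integer.
By \eqref{eq:symbol}, we need $\kappa p\eta A>j+i\eta$.
This is clear if $j<0$.
If $j=0$, it holds because \eqref{eq:growth} for $k-1$ gives $pA\ge i(1-4\eta)$.
If $j\ge1$, it holds because $p\eta>1$ and \eqref{eq:growth} for $k$ gives $A\ge j(1-4n\eta)$.

By Lem.\ \ref{lem:casimir}, $\sigma(C_i)$ therefore kills $\gr\cM[1/p]$.
For large~$k$ we have $\gr\cM=(\gr_{\kappa m}\overline\cM)[\sigma(\varpi)]$, by Lem.\ \ref{lem:groebner}(2).
So by \eqref{eq:symbol}, $\gr_{\kappa m}\overline\cM$ is supported on $\bA^{N^+}\times Z_0$.
This gives the claims on supports and dimensions, since on $\overline\cM$ our filtration is linearly equivalent to the one defined by the $b_{ij}$ alone.
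Lem.\ \ref{lem:regular} now shows that $f$ is $\overline\cM$-regular. Applied over $\cO_{E'}\ps{K_1}$ to the $\phi_l$ specialized at~$x$, followed by a uniformizer, it gives the claims on~$M_x$.

Let $\kappa>\kappa_0$. By Lem.\ \ref{lem:cycle}, the step of index~$a$ of the filtration on $\overline\cM$ has colength asymptotic to
\[
\frac{e(\pi^\vee)}{\kappa^{N^+}\prod_lm_l}\cdot\frac{a^{n^2}}{(n^2)!}.
\]
This step contains $(b_{ij})^a\overline\cM$, whose colength is asymptotic to $p^Na^{n^2}/(n^2)!$. Hence
\[
e(\pi^\vee)\le\kappa_0^{N^+}p^N\prod_{i=1}^ni!\le\kappa_0^{N^+}e_0.
\]
Finally $n\eta\le1/(10n^2)\le1/40$, so $N^+\log\kappa_0\le\frac34n^2\cdot6n\eta\le0.45<\log2$.
\end{proof}

\subsection{Points in characteristic~$p$}
Let $C$ be a field of Hahn series $k(\!(z^{\bR})\!)$, with $k\supset\bF$ algebraically closed, and let $x:R_\infty\to\cO_C$ be a local homomorphism.
For a complete valued field~$L$ and weights~$w$ of either kind, let $D_L(w)$ be the Banach algebra of series $\sum a_\alpha b^\alpha$ over~$L$ with $v(a_\alpha)+w\cdot\alpha\to\infty$.
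Put $D:=D_C(w)$, and let $M_x(w)$ be the quotient of $D^h$ by the images of the $\phi_l$ specialized at~$x$.

\begin{lemma}\label{lem:exact}
The Koszul complex of the $\phi_l$ on $D^h$ is a resolution of $M_x(w)$, and it is split by bounded $C$-linear maps.
\end{lemma}

\begin{proof}
We first check that filtered arguments work over~$D$, although $v$ is not discrete.
Let $I\subset D^a$ be a submodule, and let $g_j\in I$ be finitely many elements whose symbols generate $\gr I$.
Let $W$ be the closed span of a set of monomials giving a basis of $\gr D^a/\gr I$ over $\gr C=k[z^\bR]\subset C$.
The graded map of $(u,r)\mapsto\sum u_jg_j+r$, for $r\in W$, has a homogeneous $\gr C$-linear section.
This section extends $C$-linearly, and is then a section of the map itself up to an operator which raises valuations by a fixed positive amount.
So each $g\in D^a$ equals $\sum u_jg_j+r$ with $r\in W$ and $v(u_jg_j),v(r)\ge v(g)$.
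As $I\cap W=0$, the $g_j$ generate $I$ strictly and $D^a=I\oplus W$ is an orthogonal sum.

In particular $D$ is Noetherian, submodules are closed and complemented, and nested submodules with equal graded modules are equal.
It follows as usual that graded free resolutions lift, and that a filtered complex of finite free modules is exact wherever its graded complex is.
So the hypothesis of Lem.\ \ref{lem:regular} holds over~$D$ if $\gr P_i$ has codimension at least~$i$.

To check this, consider the analogue of $P_i$ over $\cO_C\ps{K_s}$. Modulo $(b_{ij})^a$, it is generated over $\cO_C$ by $O(a^{n^2-i})$ elements, by Nakayama's lemma and Prop.\ \ref{prop:upper}.
The monomials of a basis of $\gr P_i$ are orthogonal in~$P_i$. So those of weight less than $a\min w_{ij}$ generate a direct sum of nonzero cyclic modules in a quotient of this $\cO_C$-module.
Since $\cO_C$ is a valuation ring, there are $O(a^{n^2-i})$ of them. So $\dim\gr P_i\le n^2-i$.
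\end{proof}

For $t>0$, let $L_t$ be the completed fraction field of the ramified Witt vectors $W_\cO(\cO_C)$ for the valuation
$v_t(\sum[a_l]\varpi^l)=\min_l(v(a_l)+lt\,v_p(\varpi))$, as in~\cite[Ch.\ 1]{FF}.
Then $v_t(p)=t$, and $\sigma(p)$ is transcendental over $\gr C$.
Lift $x$ to $\tilde x:R_\infty\to W_\cO(\cO_C)$ by taking Teichm\"uller lifts of the coordinates $f,y$.

\begin{lemma}\label{lem:lift}
Fix $w$. For all large~$t$, the symbol of $C_i-S_i(\tilde x)\in D_{L_t}(w)$ kills $\gr M_x(w)\otimes_{\gr C}\gr L_t$.
\end{lemma}

\begin{proof}
Let $d_1,d_2$ be the last two Koszul differentials over~$D$, and $\tilde d_1,\tilde d_2$ those over $D_{L_t}(w)$.
By Lem.\ \ref{lem:exact} there are bounded linear maps with $s_0d_1+d_2s_1=1$. There is also an orthogonal projector $\mathrm{pr}$ on $D^h$ with kernel $\operatorname{im}d_1$.

For a bounded $C$-linear map~$T$, let $[T]$ be obtained by taking Teichm\"uller lifts of its matrix entries in the monomial bases.
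This preserves operator valuations, and respects sums and products up to a relative error of valuation $t\,v_p(\varpi)$.
The entries of $\tilde d_j-[d_j]$ are divisible by~$\varpi$, and this map is bounded for one value of~$t$. So its valuation tends to infinity with~$t$.
Hence the same is true for
\[
\Delta:=1-[s_0]\tilde d_1-\tilde d_2[s_1]\qquad\text{and}\qquad[\mathrm{pr}]\,\tilde d_1.
\]

Let $t$ be large and $0\neq g=\tilde d_1u$. We may replace $u$ by $[s_0]g+\Delta u$. Iterating, we arrange $v(u)\ge v(g)+v(s_0)$.
Then $v([\mathrm{pr}]g)>v(g)$, which means that $\sigma(g)$ maps to zero in $\gr M_x(w)\otimes\gr L_t$.
By Lem.\ \ref{lem:casimir}, this applies to $g=(C_i-S_i(\tilde x))e_j$.
\end{proof}

Let $\Xi$ be the product of the $n$ variables $\xi_{ij}$ with $j\equiv i+1\pmod n$, and put $w_*:=n/(n-1+p)$.
For a scalar~$c$, let $\mathcal H_c$ be the set consisting of $H_{n,1}(b)-c$ and the other $H_{i,j}(b)$ with $j<i$. Here $H_{i,j}(b)$ is a fixed homogeneous lift of $H_{i,j}$ written in ordered monomials.

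\begin{prop}\label{prop:charp}
Suppose that $\Xi$ is not nilpotent on $\gr M_x(w^\sharp)$.
Then there is $c\in C$ with $v(c)=n$ such that, for all $0<w\le w_*$, the symbols of the elements of $\mathcal H_c$ are nilpotent on $\gr M_x(w)$.
\end{prop}

\begin{proof}
For the weights $w^\sharp$ and large~$t$, we have $v(E_{ij})=\mu(1,t)-\epsilon_{ij}t$, with $\mu(1,t)<0$.
Along a permutation of $i$ indices, the $\epsilon$'s sum to at most $i/n$. So their sum is at most~$0$, except for the $n$-cycle defining~$\Xi$, for which it is~$1$.
Thus $v(C_i)\ge i\mu(1,t)$ for $i<n$, and $v(C_n)=n\mu(1,t)-t$. If the minimum defining $\mu(1,t)$ is attained only once, then $\sigma(C_n)$ is a unit times a power of~$\Xi$.
Since $\gr M_x(w^\sharp)\ne0$, Lem.\ \ref{lem:lift} shows that $S_i(\tilde x)$ cannot dominate~$C_i$. So for large~$t$,
\begin{equation}\label{eq:sen}
v_t(S_i(\tilde x))\ge i\mu(1,t)\quad(i<n),\qquad v_t(S_n(\tilde x))\ge n\mu(1,t)-t.
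\end{equation}
Since $\Xi$ is not nilpotent, the last inequality is an equality when the minimum is attained only once.

Now take $w\le w_*$ and $t=wp^{k-1}(p-1)$ with $k$ large. As $w_*<1$, we have $\mu(1,t)>\mu(w,t)$. Also, the identity
\[
n\bigl(p^l-(l+1)t\bigr)-t=(n-1)\bigl(w_*p^l-(l+1)t\bigr)+\bigl(w_*p^{l+1}-(l+2)t\bigr)
\]
shows that $n\mu(1,t)-t\ge n\mu(w_*,t)$.
By \eqref{eq:sen}, $C_i$ therefore strictly dominates $S_i(\tilde x)$ in $D_{L_t}(w)$, unless $i=n$ and $w=w_*$.

In that remaining case, $1/p<w_*<1$ implies that the minimum defining $\mu(1,t')$ is attained only at $l=k-1$, for all $t'$ near~$t$.
So $v_{t'}(S_n(\tilde x))=np^{k-1}-(nk+1)t'$ near~$t$, and at $t$ this equals $v(C_n)$.
The slope shows that $\sigma(S_n(\tilde x))=\sigma(c)^{p^{k-1}}\sigma(p)^{-nk-1}$ for some $c\in C$ with $v(c)=n$.
In all cases, we conclude from Lem.\ \ref{lem:lift} and \eqref{eq:symbol} by comparing coefficients of powers of~$\sigma(p)$.
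\end{proof}

\subsection{Points of large type}
Call a point $x:R_\infty\to\cO_{E'}$ \emph{good} if, after enlarging~$E'$, there is $c\in\cO_{E'}$ with
\[
0<w_c:=v(c)/(n-1+p)<v(p)
\]
such that the symbols of the elements of $\mathcal H_c$ are nilpotent on $\gr M_x[1/p]$ for every weight $0<w\le w_c$.

\begin{prop}\label{prop:good}
Let $\fa$ be as in Thm.\ \ref{thm:main}(2). For large~$d$, every point congruent modulo~$p$ to a point of $R_\infty/\fa$ of type~$d$ is good.
\end{prop}

\begin{proof}
If not, choose points $x_\nu$ of $R_\infty/\fa$ of types $d_\nu\to\infty$, and points $x'_\nu\equiv x_\nu\pmod p$ which are not good.
Put $v_\nu:=p^{d_\nu-1}(p-1)v_p$, and fix a nonprincipal ultrafilter.
Let $C$ be the ring of sequences $(a_\nu)$ in $\overline\bQ_p$ with $v_\nu(a_\nu)$ bounded below, modulo those with $\lim v_\nu(a_\nu)=\infty$.
This is an algebraically closed, spherically complete field of characteristic~$p$ with value group~$\bR$, hence a field of Hahn series~\cite{Kap}.
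The two sequences of points have the same limit $x:R_\infty\to\cO_C$.

\emph{Step 1: the type.}
Let $W_\nu$ be the dual of the representation $\tau\otimes V\subset\Pi_{x_\nu}$.
The element $\exp(p^{d_\nu+1+\epsilon_{ij}}E_{ij})$ acts trivially on~$\tau$. If $j\equiv i+1\pmod n$, then $\exp(p^{d_\nu+\epsilon_{ij}}E_{ij})$ acts by a nontrivial scalar.
So, for $s=2p^2+1$ and large~$\nu$, the eigenvalues of $b_{ij}$ on $W_\nu$ have $v_\nu$-valuation at least $w^\sharp_{ij}$, with equality if $j\equiv i+1$.
Hence $W_\nu$ is a quotient of $D_{E'}(w^\sharp)^h$ by a closed submodule containing the images of the~$\phi_l$.
For the quotient valuation, each $b_{ij}$ with $j\equiv i+1$ raises valuations by exactly $w^\sharp_{ij}$, as its characteristic polynomial shows.
Therefore $\Xi$ is not nilpotent on $\gr M_{x_\nu}[1/p]$ for the weights~$w^\sharp$.

Also, $\fm^a$ maps $M_\infty/\fa$ into $(\varpi,b_{ij})M_\infty/\fa$ for some~$a$. Computing in $W_\nu$, we find that $v_\nu(x_\nu(\fm))$ is bounded below by a positive constant. So $x$ is local.

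\emph{Step 2: relations spread out.}
Let $Q\in D_C(w)$ be a finite sum of monomials such that $\sigma(Q)^a$ kills $\gr M_x(w)$.
Then each $Q^ae_j$ can be written $\sum_l\phi_l(u_l)+r$ with $v(r)>v(Q^a)$, and we may truncate the $u_l$ to finite sums.
Represent the coefficients of $Q$ and of the $u_l$ by sequences. The coefficients of the resulting remainders $r_\nu$ are uniformly bounded, and converge to those of~$r$.
So there is a neighbourhood of $w$ on which $v_\nu(r_\nu)>v_\nu(Q_\nu^a)$ for almost all~$\nu$.
For these weights $\sigma(Q_\nu)$ is nilpotent on $\gr M_{x_\nu}[1/p]$, and likewise for~$x'_\nu$.

\emph{Step 3: conclusion.}
By Steps 1 and 2, $x$ satisfies the hypothesis of Prop.\ \ref{prop:charp}. Let $c=(c_\nu)$ be the resulting scalar, so that $w_{c_\nu}\to w_*$.
By Prop.\ \ref{prop:upper}, in $M_\infty$ some power $H_{i,j}(b)^ae_l$ is a sum of terms of higher degree in~$b$ and terms with coefficients in~$\fm$.
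This gives the required nilpotence at $x'_\nu$ for all $w$ up to a fixed $w_0>0$.
Cover $[w_0,w_*]$ by finitely many of the neighbourhoods of Step~2. It follows that $x'_\nu$ is good for almost all~$\nu$, a contradiction.
\end{proof}

\begin{proof}[Proof of Thm.\ \emph{\ref{thm:main}}]
Let $x$ be a good point, with $E'$ as large as we like, and let $\varpi'$ be a uniformizer of~$E'$.
Let $\Pi'\subset\Pi_x$ be a nonzero closed $G$-stable subspace.
The dual $M'$ of its unit ball is a torsion free quotient of~$M_x$, and $\overline{M'}=M'/\varpi'$ is dual to a nonzero subrepresentation of (an extension of scalars of)~$\pi$.

Since $x$ is good, Lem.\ \ref{lem:cycle} applies to $M'$, with $S=\cO_{E'}$ and $u=v(\varpi')/w_c$. Put $z=\sigma(\varpi')$.
The components of the cycle $Y_1$ are then components of the complete intersection $\mathcal Y$ in $(z,\xi)$-space defined by the symbols of~$\mathcal H_c$.
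The fibres of $\mathcal Y$ over $z\ne0$ are the schemes of Lem.\ \ref{lem:hitchin}(2). So $\mathcal Y$ is generically reduced, and $\GL_n(\bF_p)$ permutes its components transitively.
The cycle $Y_1$ is invariant under $\GL_n(\bF_p)$, because $K$ acts on $M'$ and the cycle does not depend on the good filtration.
Hence $Y_1=a[\mathcal Y]$ for an integer~$a$. Since $\mathcal Y$ degenerates to $\bA^1\times Z_0$, we obtain
\[
\CC(\overline{M'})=a[Z_0].
\]
Lem.\ \ref{lem:structure} gives $a\ge1$, and Prop.\ \ref{prop:upper} gives $a<2$. So $a=1$.

Taking $\Pi'=\Pi_x$ proves (1), provided that some good point exists.
The module $M_\infty/(y)$ is finite free over $\cO\ps{K_1}$. So each smooth character of $1+p^d\fP$ has a nonzero finite-dimensional eigenspace in its dual, and $R_\infty/(y)$ has points of every type.
By Prop.\ \ref{prop:good}, some of them are good.

For general~$\Pi'$, let $M''$ be the kernel of $M_x\to M'$. By additivity $\CC(M''/\varpi')=0$, so $M''$ has dimension at most~$N$.
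By Prop.\ \ref{prop:upper} it vanishes, and $\Pi'=\Pi_x$.
Thus $\Pi_x$ is absolutely topologically irreducible for every good~$x$, and (2) follows from Prop.\ \ref{prop:good}.
\end{proof}

\end{document}
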